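\documentclass[a4paper,12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sq}{Sq}

\title{One can hear real projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every dimension the round real projective space is determined, among all closed Riemannian manifolds, by the spectrum of its Laplacian on functions. This was known in dimensions at most six. In fact it is enough that the frequencies agree up to errors tending to zero. The proof reads off from the spectrum that the geodesic flow is periodic and whether its orbits reverse orientation, and then applies a sharp volume inequality. We also show that, in every dimension, a manifold isospectral to a spherical space form with fundamental group of even order has constant curvature. By contrast, we exhibit isospectral compact symmetric spaces of higher rank that are not locally isometric.
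\end{abstract}

MSC~2020: 58J53, 58J50, 53C22

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold. Its \emph{spectrum} is the list $0=\lambda_0<\lambda_1\le\cdots$ of eigenvalues of the Laplacian $\Delta$ on functions, repeated according to multiplicity, and its \emph{frequencies} are the numbers $\sqrt{\lambda_j}$. In the language of Kac \cite{K}, a property can be \emph{heard} if the spectrum determines it. Since Milnor's example \cite{Mi1}, many properties have turned out to be inaudible. B\'erard and Webb \cite{BW} showed that the Neumann spectrum of a bordered surface does not even reveal whether it is orientable, and asked what happens for closed manifolds. For closed hyperbolic surfaces, orientability is audible \cite{DR}.

It is much harder to prove that a given manifold \emph{is} determined by its spectrum, because nothing may be assumed about the topology of a competitor. The classical test cases are the sphere $S^n$ and the projective space $\RP^n$, with their metrics of curvature $1$. Berger \cite{Be1} and Tanno \cite{T1} proved that both are determined by their spectra when $n\le6$. Their method rests on the sign of a quadratic curvature term in the heat expansion, and this term is indefinite for $n\ge7$. In higher dimensions the round metrics are known to be spectrally isolated \cite{T2}; see \cite{Z} for further work on the problem.

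This paper settles the case of projective space. \emph{For every $n\ge2$, a closed Riemannian manifold isospectral to $\RP^n$ is isometric to $\RP^n$.} We need only assume that $\sqrt{\lambda_j(M)}-\sqrt{\lambda_j(\RP^n)}\to0$ (Theorem~\ref{main}). We also prove that \emph{a closed manifold isospectral to a space form $S^n/\Gamma$ with $|\Gamma|$ even has constant curvature $1$} (Theorem~\ref{forms}). The method does not settle the case of $S^n$ itself, or of its quotients of odd order.

We know of no earlier explicit example of a closed manifold of dimension at least seven that is determined by its spectrum.

The closest earlier results concern manifolds all of whose geodesics are closed. Duistermaat and Guillemin \cite{DG} showed that this property is audible. Pries \cite{P} and Lin and Schmidt \cite{LS} showed that such a metric on $\RP^n$ has constant curvature if $n\ne3$; the second paper relies on work of Radeschi and Wilking \cite{RW}. These results identify the metric once the topology is given, and our task is to hear the topology. We do this through a volume inequality (Theorem~\ref{volume}), which extends computations of Weinstein \cite{W} and Yang \cite{Y} to flows whose orbits need not all have the same length. The proof of Theorem~\ref{main} is independent of \cite{P,LS,RW}, while that of Theorem~\ref{forms} uses \cite{RW}.

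Section~\ref{Periodic} reviews periodic geodesic flows and explains what the spectrum says about them. Section~\ref{Cover} determines the homotopy type of the universal cover, and section~\ref{Weinstein} computes its volume. Projective spaces are treated in section~\ref{Projective}, and the other space forms of even order in section~\ref{Even}. Section~\ref{Conclusion} gives the examples of higher rank and lists some open problems.

\section{Periodic geodesic flows}\label{Periodic}

Throughout, $M$ is closed and connected, of dimension $n\ge2$. Its unit tangent bundle $SM$ is then connected. We write $\varphi_t$ for the geodesic flow and $\sigma_n$ for the volume of the unit sphere $S^n$. Geodesics have unit speed, and vector fields along them are normal.

A number $T>0$ is a \emph{period} of $M$ if $\varphi_T$ is the identity of $SM$. The periods, if there are any, are the multiples of a least one. If $T$ is a period, each prime closed geodesic has length $T/k$ for some integer $k$, which may depend on the geodesic.

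Suppose that $T$ is a period. Then every Jacobi field is $T$-periodic. Hence the times conjugate to $0$ along a geodesic recur with period $T$, and $T$ itself has multiplicity $n-1$. Let $\nu(T)$ be the number of conjugate times in $(0,T]$, counted with multiplicity. Clearly $\nu(T)\ge n-1$ and $\nu(qT)=q\nu(T)$ for positive integers $q$.

\begin{lemma}\label{parity}
The number $\nu(T)$ is the same for all geodesics. It is odd if and only if the closed geodesics of length $T$ reverse orientation.
\end{lemma}

\begin{proof}
Consider the index form
\[
I(Y,Y)=\int\bigl(|Y'|^2-\langle R(Y,c')c',Y\rangle\bigr)\,dt
\]
on fields along $c|_{[0,T]}$ that vanish at both ends. By the Morse index theorem its index is $\nu(T)-(n-1)$. Its nullity is $n-1$ for every $c$, so the index is a locally constant function of $c'(0)\in SM$, hence constant.

Let $J_1,\dots,J_{n-1}$ be a basis of the Jacobi fields vanishing at $0$. The $n$-vector $c'\wedge J_1\wedge\dots\wedge J_{n-1}$ is $T$-periodic, and at each conjugate time it vanishes to order equal to the multiplicity. Relative to an orientation carried continuously along $c$, its signs at times $\varepsilon$ and $T+\varepsilon$ therefore differ by $(-1)^{\nu(T)}$, for small $\varepsilon>0$.
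\end{proof}

A closed geodesic of low index limits the size of $\nu(T)$. Here the \emph{index} of a closed geodesic is the index of $I$ on all $H^1$ fields along the closed curve.

\begin{lemma}\label{short}
Let $T$ be a period, and let $c$ be a prime closed geodesic of length $T/k$ and index $i$. Then
\[
\nu(T)\le k(i+n-1).
\]
If $i=0$ and equality holds, then $T/k$ is a period.
\end{lemma}

\begin{proof}
Put $\ell=T/k$. Let $\cH$ be the space of $H^1$ fields along $c|_{[0,T]}$ vanishing at both ends, and let $\cH_0$ be the subspace of those that also vanish at $\ell,2\ell,\dots,(k-1)\ell$. It has codimension $(k-1)(n-1)$. It is the $I$-orthogonal sum of $k$ subspaces, each of which can be regarded as a space of fields along the closed curve $c$. So the index of $I$ on $\cH_0$ is at most $ki$, and
\[
\nu(T)-(n-1)\le ki+(k-1)(n-1).
\]
This is the stated inequality.

Suppose that $i=0$ and that equality holds. Then $I\ge0$ on $\cH_0$, and $I$ is negative definite on a subspace $W$ of dimension $(k-1)(n-1)$. Thus $\cH=W\oplus\cH_0$. Let $J$ be a Jacobi field with $J(0)=0$. It lies in the null space of $I$ on $\cH$. Writing $J=Y+Z$ with $Y\in W$ and $Z\in\cH_0$, we get $I(Y,Y)=I(Z,Z)\ge0$. Hence $Y=0$, and $J(\ell)=0$.

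The restriction of $J$ to $[0,\ell]$ is now a field along the closed curve $c$ with $I(J,J)=0$. Since $I\ge0$ on such fields, this restriction lies in the null space, so $J$ is $\ell$-periodic. The same argument applies with any other initial point on $c$. For small $\varepsilon>0$, the Jacobi fields vanishing at $0$ and those vanishing at $\varepsilon$ together span all Jacobi fields. Therefore the differential of $\varphi_\ell$ at its fixed point $c'(0)$ is the identity. But $\varphi_\ell$ has finite order, so it is an isometry of some metric on the connected manifold $SM$. It must be the identity.
\end{proof}

Say that the frequencies of $M$ \emph{cluster along} a set $P\subset\R$ if the distance from $\sqrt{\lambda_j}$ to $P$ tends to $0$. The integer $\nu(T)$ is the Maslov index of the orbits of length $T$, and it appears in the following classical theorem.

\begin{theorem}[Duistermaat--Guillemin {\cite[\S3]{DG}}, Colin de Verdi\`ere \cite{CdV}]\label{cluster}
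If $T$ is a period of $M$, then the frequencies of $M$ cluster along $\frac{2\pi}{T}\bigl(\Z+\frac{\nu(T)}4\bigr)$.
\end{theorem}

We shall use the converse, which also goes back to \cite{DG}.

\begin{prop}\label{hear}
If the frequencies of $M$ cluster along $\frac{2\pi}{T}\bigl(\Z+\frac\theta4\bigr)$, then $T$ is a period and $\nu(T)\equiv\theta\pmod4$.
\end{prop}

\begin{proof}
By hypothesis, the unitary operator $U=\exp(-iT\sqrt\Delta)$ differs from a scalar by a compact operator. Let $a$ be a smooth function on $SM$, which we identify with the unit cotangent bundle, and let $A$ be a pseudodifferential operator of order $0$ with principal symbol $a$. Then $U^{-1}AU-A$ is compact. By Egorov's theorem it is a pseudodifferential operator of order $0$ with principal symbol $a\circ\varphi_T-a$, so this symbol vanishes. As $a$ is arbitrary, $\varphi_T$ is the identity. The congruence now follows from Theorem~\ref{cluster}.
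\end{proof}

\section{The universal cover}\label{Cover}

Let $T$ be a period of $M$, and let $N$ be the universal cover of $M$. The time-$T$ map of the geodesic flow of $N$ covers the identity of $SM$. Since $SN$ is connected, there is a deck transformation $g$ of $N$ such that
\begin{equation}\label{deck}
\varphi_T=dg\quad\text{on }SN.
\end{equation}
Conjugating by $v\mapsto-v$ gives $\varphi_{-T}=dg$, so $g^2=1$. Thus $2T$ is a period of $N$, and $N$ is compact. We have $g=1$ exactly when the closed geodesics of length $T$ in $M$ are contractible.

Now let $L$ be any period of $N$. Fix $x\in N$, and consider the map
\begin{equation}\label{E}
E:(\R/L\Z)\times S_xN\to N,\qquad E(t,v)=\exp_x(tv).
\end{equation}
Let $y$ be a regular value of $E$. Its preimages correspond to the geodesics from $x$ to $y$ of length less than $L$. These are finite in number; let $\mu_1,\dots,\mu_s$ be their indices. Every geodesic from $x$ to $y$ is obtained by prolonging one of them by a multiple of $L$, and $y$ is not conjugate to $x$ along any of them. By Morse theory \cite[\S17]{Mi2}, the loop space $\Omega N$ has the homotopy type of a complex whose cells have the dimensions
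\begin{equation}\label{cells}
\mu_i+q\,\nu(L),\qquad 1\le i\le s,\quad q\ge0.
\end{equation}
In particular, the number of cells in each dimension is bounded.

The next statement is a variant of the Bott--Samelson theorem \cite[Chapter 7]{Bes}.

\begin{prop}\label{sphere}
If $n$ is odd, or if $g\ne1$, then $N$ is a homotopy sphere.
\end{prop}

\begin{proof}
McCleary \cite{McC} proved that if the loop space of a simply connected closed manifold has bounded Betti numbers over $\F_p$, then the $\F_p$-cohomology algebra of the manifold is generated by one element. By \eqref{cells}, we therefore have for each prime $p$
\[
H^*(N;\F_p)=\F_p[z]/(z^{m+1}),\qquad \deg z=a\ge2,\quad am=n,
\]
where $a$ and $m$ may depend on $p$. It suffices to show that $m=1$ for every $p$.

If $a$ is odd, then $z^2=0$. This is clear for odd $p$. For $p=2$ we have $z^2=\Sq^1\Sq^{a-1}z$, and $H^{2a-1}(N;\F_2)=0$. Consequently, if $m\ge2$ for some prime, then $a$ and $n$ are even and $\chi(N)=m+1\ge3$. This settles the case of odd $n$.

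Suppose that $g\ne1$ and $\chi(N)\ge3$. Take $p>n+1$. For this prime too we have $m\ge2$, so $a$ is even and $a<n$. Then $H^a(N;\F_p)$ injects into $H^a(SN;\F_p)$. By \eqref{deck}, $dg$ is homotopic to the identity, so $g^*z=z$. The Lefschetz number of $g$ is thus congruent to $m+1$ modulo $p$, and is not zero. This is impossible, since $g$ has no fixed point.
\end{proof}

\begin{prop}\label{degree}
If $n$ is odd, the map $E$ has degree $\pm\nu(L)/(n-1)$.
\end{prop}

\begin{proof}
The Jacobian of $E$ is the $n$-vector used in Lemma~\ref{parity}. With suitable orientations, the degree is therefore $\beta=\sum_i(-1)^{\mu_i}$. Since $N$ is orientable, $\nu(L)$ is even. By \eqref{cells}, the $K$-skeleton of our complex has Euler characteristic $K\beta/\nu(L)+O(1)$ as $K\to\infty$.

On the other hand, $\Omega N\simeq\Omega S^n$ has Betti number $1$ in each degree divisible by the even number $n-1$, and $0$ in all other degrees. The $K$-skeleton has the same Betti numbers below degree $K$, and a bounded one in degree $K$. So its Euler characteristic is also $K/(n-1)+O(1)$.
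\end{proof}

\section{An argument of Weinstein}\label{Weinstein}

When all prime geodesics have the same length, the geodesic flow is a free circle action, and Weinstein \cite{W} observed that the volume is then a characteristic number of this action. He and Yang \cite{Y} evaluated it for spheres by means of the Gysin sequence. We follow their approach, using equivariant cohomology to allow for shorter orbits.

\begin{prop}\label{formula}
Let $N$ be a Riemannian homotopy $n$-sphere with period $L$. Then
\begin{equation}\label{vol}
\vol(N)=\frac{b}{2h}\Bigl(\frac L{2\pi}\Bigr)^n\sigma_n,
\end{equation}
where $b$ and $h$ are positive integers with the following properties.
\begin{enumerate}
\item If $n$ is even, then $b\le2$. If $n$ is odd, then $b=\nu(L)/(n-1)$.
\item If $N$ has a prime closed geodesic of length $L/k$, then $k$ divides $h$.
\item If all prime closed geodesics have length $L$, then $h=1$.
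\end{enumerate}
\end{prop}

\begin{proof}
The circle $S^1=\R/L\Z$ acts on $X=SN$ with finite isotropy groups. Let $B=X\times_{S^1}ES^1$, and let $e\in H^2(B)$ be the Euler class of the circle bundle $p:X\times ES^1\to B$. Coefficients are integers unless indicated. The Gysin sequence is
\begin{equation}\label{Gysin}
\cdots\to H^{j-2}(B)\xrightarrow{\,e\,}H^j(B)\xrightarrow{p^*}H^j(X)\xrightarrow{p_!}H^{j-1}(B)\to\cdots,
\end{equation}
and all its terms are finitely generated.

Let $\alpha$ be the contact form on $X$ and $\xi$ the geodesic vector field. Since the isotropy groups are finite, $H^*(B;\R)$ is the cohomology of the complex of basic forms on $X$. It vanishes above degree $2n-2$. Up to sign, $e$ is represented by $d\alpha/L$, and $p_!$ is given on invariant forms by $L\,\iota_\xi$. For a closed basic form $\omega$ of degree $2n-2$, put
\[
\phi[\omega]=\frac1L\int_X\alpha\wedge\omega .
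\]
This depends only on the class of $\omega$, and defines a homomorphism from $H=H^{2n-2}(B)$ to $\R$. Let $u\in H$ be the image under $p_!$ of a generator of $H^{2n-1}(X)$. Then $|\phi(u)|=1$, while
\begin{equation}\label{Liouville}
|\phi(e^{n-1})|=\frac{(n-1)!\,\sigma_{n-1}\vol(N)}{L^n}=2\Bigl(\frac{2\pi}L\Bigr)^n\frac{\vol(N)}{\sigma_n}.
\end{equation}
Here we used the identity $(n-1)!\,\sigma_{n-1}\sigma_n=2(2\pi)^n$.

By \eqref{Gysin}, $H/\Z u$ is isomorphic to the finite group $H^{2n}(B)$. So $H$ has rank one. Define
\[
h=|H/\Z u|=|H^{2n}(B)|,\qquad b=|H/\Z e^{n-1}|.
\]
For an element $w\in H$ of infinite order, $|H/\Z w|$ is proportional to $|\phi(w)|$. Hence $|\phi(e^{n-1})|=b/h$, and \eqref{vol} follows from \eqref{Liouville}.

An orbit of length $L/k$ has isotropy group $\Z/k$. Restriction to this orbit sends $e^n$ to a generator of $H^{2n}(B(\Z/k))\cong\Z/k$, which proves (2). If the action is free, $B$ is homotopy equivalent to a manifold of dimension $2n-2$, which proves (3). It remains to compute $b$.

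Let $n$ be even. Then $H^n(X)=\Z/2$, and $H^j(X)=0$ for the other $j$ with $0<j<2n-1$. Multiplication by $e^{n-1}$ is the composite of the maps $e:H^{2j-2}(B)\to H^{2j}(B)$ for $1\le j\le n-1$. Their cokernels embed in the groups $H^{2j}(X)$, so $b\le2$.

Let $n=2r+1$. Then $H^j(X)=\Z$ for $j=0,n-1,n,2n-1$, and the other groups vanish. Restriction to a fibre $S_xN$ is an isomorphism in degree $n-1$, and $H^n(X)$ is generated by the pullback $z$ of the orientation class of $N$. By \eqref{Gysin}, $H^*(B)$ agrees with $\Z[e]$ in degrees less than $n-1$, and
\[
H^{n-1}(B)/\Z e^r\cong H^{n-1}(X),\qquad H^{n-1}(B)/\Z\,p_!z\cong H^{n+1}(B)\cong H.
\]
The first isomorphism is induced by $p^*$, and the other two by multiplication by $e$ and by $e^{r-1}$. Therefore
\[
H/\Z e^{n-1}\cong H^{n-1}(X)/\Z\,p^*p_!z .
\]
Represent $z$ by an invariant form $\zeta$. The value of $p^*p_!z$ on $S_xN$ is $\pm L\int_{S_xN}\iota_\xi\zeta$. Up to sign, this is the integral of $\zeta$ over the cycle $(t,v)\mapsto\varphi_t(v)$, where $(t,v)\in S^1\times S_xN$. That integral is the degree of the map \eqref{E}, so $b=\nu(L)/(n-1)$ by Proposition~\ref{degree}.
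\end{proof}

\begin{cor}\label{spherevol}
A Riemannian homotopy $n$-sphere $N$ with period $L$ has volume at most $(L/2\pi)^n\sigma_n$.
\end{cor}

\begin{proof}
We must show that $b\le2h$, and we may assume that $n$ is odd. By the Lyusternik--Fet argument, $N$ has a nonconstant closed geodesic of index at most $n-1$. Indeed, otherwise Morse theory would make the pair $(\Lambda N,N)$ of free loops and constant loops $(n-1)$-connected (see \cite[\S22]{Mi2}, where degenerate critical points are allowed), whereas $\pi_{n-1}(\Lambda N,N)\cong\pi_n(N)\ne0$.

The underlying prime geodesic also has index at most $n-1$. If its length is $L/k$, Lemma~\ref{short} gives $b=\nu(L)/(n-1)\le2k\le2h$.
\end{proof}

\section{Real projective spaces}\label{Projective}

We can now characterize projective space by its volume.

\begin{theorem}\label{volume}
Suppose that $\pi$ is a period of $M$. If $n$ is even, suppose also that the closed geodesics of length $\pi$ are not contractible. Then
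\[
\vol(M)\le\vol(\RP^n)=\tfrac12\sigma_n,
\]
and equality holds only if $M$ is isometric to $\RP^n$.
\end{theorem}

\begin{proof}
Let $N$ and $g$ be as in \eqref{deck}, with $T=\pi$. By Proposition~\ref{sphere}, $N$ is a homotopy sphere. If $g=1$, Corollary~\ref{spherevol} gives $\vol(M)\le\vol(N)\le2^{-n}\sigma_n<\frac12\sigma_n$.

So let $g\ne1$. The manifold $N/\langle g\rangle$ covers $M$ and satisfies the same hypotheses. We may therefore assume that $M=N/\langle g\rangle$. Let $\tau$ be the least period of $M$. On $SN$ the map $\varphi_\tau$ is the identity or $dg$. Since $\varphi_\pi$ is a power of it, $\varphi_\tau=dg$. Apply Proposition~\ref{formula} with $L=2\tau$:
\begin{equation}\label{half}
\vol(M)=\frac b{2h}\Bigl(\frac\tau\pi\Bigr)^n\frac{\sigma_n}2 .
\end{equation}

Let $c$ be a shortest noncontractible closed geodesic of $M$. It is prime and has index $0$. Write its length as $\tau/k$. Its lift to $N$ is a prime closed geodesic of length $L/k$, so $h\ge k$. By Lemma~\ref{short} and the minimality of $\tau$,
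\begin{equation}\label{strict}
\nu(\tau)\le k(n-1),\quad\text{with strict inequality if }k>1.
\end{equation}
If $n$ is odd, then $b=2\nu(\tau)/(n-1)$. If $n$ is even, then $b\le2$. In both cases $b\le2k\le2h$, and $b<2h$ if $k>1$. As $\tau\le\pi$, the inequality follows from \eqref{half}.

Suppose that equality holds. Then $\tau=\pi$ and $k=1$, so $\nu(\pi)=n-1$ by \eqref{strict}. Thus no geodesic has a conjugate time in $(0,\pi)$. Fix $x\in N$ and $o\in S^n$, and identify $T_oS^n$ isometrically with $T_xN$. All geodesics from $x$ reach $gx$ at time $\pi$, so we can define
\[
f:S^n\to N,\qquad f(\exp_otv)=\exp_xtv\qquad(|v|=1,\ 0\le t\le\pi).
\]
This map is a local diffeomorphism away from $-o$. It is also one near $-o$, because $\exp_x((\pi-s)v)=\exp_{gx}(-s\,dg(v))$. So $f$ is a covering map, and hence a diffeomorphism. It follows that the injectivity radius of $N$ is at least $\pi$.

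Berger's isoembolic inequality \cite{Be2} states that a closed $n$-manifold with injectivity radius at least $\pi$ has volume at least $\sigma_n$, with equality only for the unit sphere. Since $\vol(N)=\sigma_n$, the manifold $N$ is the unit sphere. The free isometric involution $g$ is then the antipodal map.
\end{proof}

Our main result follows.

\begin{theorem}\label{main}
Let $n\ge2$, and let $M$ be a closed connected Riemannian manifold, of any dimension, such that
\[
\sqrt{\lambda_j(M)}-\sqrt{\lambda_j(\RP^n)}\longrightarrow0\qquad(j\to\infty).
\]
Then $M$ is isometric to $\RP^n$. In particular, $\RP^n$ is determined by its spectrum among all closed Riemannian manifolds.
\end{theorem}

\begin{proof}
By Weyl's law, $M$ has the dimension and the volume of $\RP^n$. The eigenvalues of $\RP^n$ are the numbers
\[
k(k+n-1)=\Bigl(k+\frac{n-1}2\Bigr)^2-\Bigl(\frac{n-1}2\Bigr)^2,\qquad k=0,2,4,\dots.
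\]
Hence the frequencies of $M$ cluster along $2\Z+\frac{n-1}2$. By Proposition~\ref{hear}, $\pi$ is a period of $M$ and $\nu(\pi)\equiv n-1\pmod4$. If $n$ is even, then $\nu(\pi)$ is odd. By Lemma~\ref{parity} the closed geodesics of length $\pi$ then reverse orientation, so they are not contractible. For either parity of $n$, we are in the equality case of Theorem~\ref{volume}.

For the last assertion, note that a closed manifold isospectral to $\RP^n$ is connected, since $0$ is a simple eigenvalue.
\end{proof}

\section{Space forms of even order}\label{Even}

The other spherical space forms have smaller volume, so Theorem~\ref{volume} does not identify them. To treat them we use the following theorem.

\begin{theorem}[Radeschi--Wilking \cite{RW}]\label{RWthm}
Let $N$ be a Riemannian manifold homeomorphic to $S^n$, $n\ge4$, all of whose geodesics are closed. Then all prime closed geodesics of $N$ have the same length.
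\end{theorem}

We also need some short closed geodesics to be audible. The generating function used below, and the study of its poles, are due to Ikeda \cite{I}.

\begin{lemma}\label{pole}
Let $n$ be odd, and let $M$ be isospectral to the space form $S^n/\Gamma$. If $\Gamma$ has an element of order $q\ge3$, then $M$ has a closed geodesic of length $2\pi/q$.
\end{lemma}

\begin{proof}
Put $\rho=(n-1)/2$ and $m=(n+1)/2$. On $M$, the operator $A=\sqrt{\Delta+\rho^2}$ has the eigenvalues $k+\rho$, with multiplicity $d_k$ equal to the dimension of the space of $\Gamma$-invariant harmonic polynomials of degree $k$. Write the eigenvalues of $\gamma\in\Gamma$ as $e^{\pm i\theta_1(\gamma)},\dots,e^{\pm i\theta_m(\gamma)}$. Molien's formula gives
\[
F(z)=\sum_{k\ge0}d_kz^k=\frac{1-z^2}{(2z)^m|\Gamma|}\sum_{\gamma\in\Gamma}\ \prod_{l=1}^m\frac1{x-\cos\theta_l(\gamma)},\qquad x=\frac{z+z^{-1}}2 .
\]
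Let $\zeta=e^{2\pi i/q}$. Since $\Gamma$ acts freely, all eigenvalues of an element of order $d$ are primitive $d$th roots of unity. So some element of $\Gamma$ has the eigenvalue $\zeta$, and every such element satisfies $\cos\theta_l(\gamma)\le\cos(2\pi/q)$ for all $l$. As $x$ decreases to $\cos(2\pi/q)$, the products belonging to these elements all tend to $+\infty$, and the other products stay bounded. Thus $F$ has a pole at $\zeta$.

The distribution $\operatorname{Tr}e^{itA}=e^{i\rho t}\sum_kd_ke^{ikt}$ is therefore singular at $t=2\pi/q$, for otherwise the Abel means $F(r\zeta)$ would stay bounded as $r\uparrow1$. By the Poisson relation \cite[\S1]{DG}, every positive singular time is the length of a closed geodesic of $M$.
\end{proof}

\begin{theorem}\label{forms}
Let $n\ge2$, and let $\Gamma\subset O(n+1)$ be a finite group of even order acting freely on $S^n$. Every closed Riemannian manifold $M$ isospectral to $S^n/\Gamma$ has constant sectional curvature $1$.
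\end{theorem}

\begin{proof}
If $n$ is even, then $S^n/\Gamma=\RP^n$, and Theorem~\ref{main} applies. For $n=3$ the assertion is classical \cite{Be1,T1}. So let $n\ge5$ be odd. The heat invariants show that $M$ has dimension $n$, volume $\sigma_n/|\Gamma|$ and average scalar curvature $n(n-1)$.

The only involution that $\Gamma$ can contain is $-I$. Hence $-I\in\Gamma$, and every eigenvalue of $M$ is an eigenvalue of $\RP^n$. By Proposition~\ref{hear}, $\pi$ is a period of $M$. Let $N$ and $g$ be as in \eqref{deck}. By Proposition~\ref{sphere}, $N$ is a homotopy sphere, and so it is homeomorphic to $S^n$. By Theorem~\ref{RWthm}, its prime closed geodesics have a common length $L$. For this period, \eqref{vol} holds with $h=1$ and $b=\nu(L)/(n-1)$. By Corollary~\ref{spherevol}, $b$ is $1$ or $2$.

Suppose first that $g\ne1$, and let $\tau$ be the least period of $N/\langle g\rangle$. As in the proof of Theorem~\ref{volume}, $\varphi_\tau=dg$ on $SN$, so $L=2\tau$. Then $b=2\nu(\tau)/(n-1)\ge2$. After rescaling to make $\tau=\pi$, the manifold $N/\langle g\rangle$ therefore attains equality in Theorem~\ref{volume}. Thus $M$ has constant curvature, and the average scalar curvature shows that the constant is $1$.

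It remains to exclude $g=1$. In that case $L=\pi/j$ for some positive integer $j$. Let $G=\pi_1(M)$ and $D=j|G|$. Comparing volumes, we find
\[
|\Gamma|=\frac2b\,(2j)^n|G|,
\]
so $2^nD$ divides $|\Gamma|$. The $|G|$-fold iterate of any closed geodesic of $M$ lifts to a closed geodesic of $N$. Hence all lengths of closed geodesics of $M$ are multiples of $\pi/D$. By Lemma~\ref{pole}, the order of every element of $\Gamma$ divides $2D$.

A Sylow $2$-subgroup of $\Gamma$ has only one involution, so it is cyclic or generalized quaternion. In either case it has a cyclic subgroup of index $2$. If $2^a$ is the largest power of $2$ dividing $D$, then $\Gamma$ therefore contains an element of order $2^{a+n-1}$. This number does not divide $2D$, a contradiction.
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The conclusion of Theorem~\ref{forms} cannot be improved to isometry. There are nonisometric isospectral lens spaces of even order, for instance of orders $64$ and $100$ \cite{LMR,DD}.

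\item For the lens space $S^{2m-1}/\langle\zeta I\rangle$, where $m\ge2$, $\zeta=e^{2\pi i/q}$ and $q\ge4$ is even, we do obtain isometry (compare \cite{I}). An isospectral manifold is a space form $S^{2m-1}/\Gamma'$ with $|\Gamma'|=q$, and its function $F$ has a pole of order $m$ at $\zeta$. So some element of $\Gamma'$ has only the eigenvalues $\zeta^{\pm1}$. This element generates $\Gamma'$ and is conjugate to $\zeta I$ in $O(2m)$. Each odd dimension $n\ge3$ thus contains infinitely many explicit, pairwise nonhomeomorphic manifolds determined by their spectra.
\end{enumerate}
\end{remarks}

\section{Inaudible symmetric spaces; concluding remarks}\label{Conclusion}

Theorem~\ref{main} might suggest that the local geometry of every compact symmetric space can be heard. This fails even if the competitor is required to be symmetric.

\begin{prop}\label{groups}
Let $m\ge1$. Give each of $U(2m+1)$, $Sp(m)$ and $SO(2m+2)$ the bi-invariant metric for which the standard characters of the maximal torus are orthonormal. Then $U(2m+1)$ is isospectral to $Sp(m)\times SO(2m+2)$. The two are not locally isometric.
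\end{prop}

\begin{proof}
The heat trace of a compact connected group with a bi-invariant metric is
\[
\sum_\lambda(\dim V_\lambda)^2\,e^{-t(|\lambda+\rho|^2-|\rho|^2)},
\]
where $\lambda$ runs over the dominant weights and $\rho$ is half the sum of the positive roots. For each of our three groups, $l=\lambda+\rho$ runs over the strictly dominant points of $\Z^r$, where $r$ is the rank. By Weyl's formula, $\dim V_\lambda$ is a constant multiple of $\det(l_i^{\,a})_{1\le i\le r,\ a\in P}$. The set $P$ is
\[
\{0,1,\dots,2m\},\qquad\{1,3,\dots,2m-1\},\qquad\{0,2,\dots,2m\}
\]
for $U(2m+1)$, $Sp(m)$ and $SO(2m+2)$ respectively.

The square of this determinant is invariant under the Weyl group and vanishes on the walls. So we may sum over all of $\Z^r$, at the cost of a constant factor. Expanding the determinants shows that the heat trace is a constant multiple of
\[
e^{t|\rho|^2}\det(s_{a+b})_{a,b\in P},\qquad\text{where }s_k=\sum_{l\in\Z}l^ke^{-tl^2}.
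\]
Since $s_k=0$ for odd $k$, the first of the three determinants is the product of the other two. Hence the heat traces of $U(2m+1)$ and of $Sp(m)\times SO(2m+2)$ differ by a factor $Ce^{ct}$. Both tend to $1$ as $t\to\infty$, so they are equal.

Finally, the second group has positive Ricci curvature, while the Ricci curvature of the first vanishes along its centre.
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The splitting of a determinant by parity is familiar in random matrix theory \cite{EL}. An, Yu and Yu \cite{AYY} used such a splitting to show that the same two groups, embedded in $SU(4m+2)$, have isospectral \emph{quotients}. Proposition~\ref{groups} is the counterpart for the groups themselves.

\item For odd $n\ge5$, our arguments determine the topology of a manifold $M$ isospectral to $S^n$. By Proposition~\ref{hear}, $2\pi$ is a period of $M$. If the corresponding deck transformation $g$ were nontrivial, the proof of Theorem~\ref{forms} would give $M$ constant curvature $1$, contradicting $\vol(M)=\sigma_n$. So $g=1$, and Corollary~\ref{spherevol} gives $\sigma_n=\vol(M)\le\vol(N)\le\sigma_n$. Thus $M=N$ is homeomorphic to $S^n$.

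\item The metric of the sphere cannot be recovered from the volume and the clustering of the frequencies. Nonround Zoll metrics \cite[Chapter 4]{Bes} share both with the round one. A proof for the sphere must use finer information about the spectrum.
\end{enumerate}
\end{remarks}

We close with two questions that our method leaves open.
\begin{itemize}
\item For $n\ge7$ and $|\Gamma|$ odd, must a manifold isospectral to $S^n/\Gamma$ have constant curvature? The case $\Gamma=1$ is the classical problem for the sphere.
\item B\'erard and Webb \cite{BW} also ask whether singular orbifolds can be distinguished spectrally from manifolds. Is $\RP^n$ determined by its spectrum among all closed Riemannian orbifolds?
\end{itemize}

\end{document}
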